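\documentclass[a4paper]{article}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
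\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\pair}[1]{\langle {#1} \rangle}
\newcommand{\abs}[1]{\lvert#1\rvert}

\title{Simplicity of quantized Higgs branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a symplectic representation of a complex reductive group
$G$, not necessarily of cotangent type. We prove that the quantum
Hamiltonian reduction of the Weyl algebra of $M$ is simple whenever
the matrix coefficients of the Weil representation are integrable
over $G$, that is, for every good or ugly gauge theory. This gives
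the simplicity conjecture of Losev, Mason-Brown and Matvieievskyi for
the terminal Higgs branches of these theories. We also treat
reductions involving simple quotients of enveloping algebras.
\end{abstract}

\section{Introduction}

Let $G$ be a connected reductive group over $\BC$ with Lie algebra
$\fg$, and let $M$ be a symplectic representation of $G$. Denote by
$\mu:M\to\fg^*$ the quadratic moment map and by $\mu^{-1}(0)$ its
scheme-theoretic zero fibre. The {\em Higgs branch} of $(G,M)$ is
$$X=X(G,M)=\Spec R,\qquad R=\BC[\mu^{-1}(0)]^G.$$

Let $\CW$ be the Weyl algebra of $M$ and $\Phi_M:\fg\to\CW$ the
symmetrized lift of $\mu$. To each $c\in(\fg^*)^G$ is attached the
quantum Hamiltonian reduction
$$\CA_c=\bigl(\CW/\CW(\Phi_M-c)(\fg)\bigr)^G.$$
Spherical Cherednik algebras of type $A$, quantized quiver varieties
and many rings of differential operators on rings of invariants are
of this form. One would like to know:
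\begin{enumerate}
\item when $\CA_c$ is a quantization of a normal variety;
\item when $\CA_c$ is a simple algebra.
\end{enumerate}
The second problem goes back to Levasseur and Stafford \cite{ls}. It
is closely tied to the conjecture of Losev, Mason-Brown and
Matvieievskyi \cite[\S5.5]{lmm} that the canonical quantization of
any conical symplectic singularity is simple.

Our answer involves only weights. Fix a maximal torus $T$ of $G$. For
a representation $V$ of $T$ and a cocharacter $\lambda\in X_*(T)$, put
$$\rho_V(\lambda)=\frac14\sum_\chi\abs{\pair{\chi,\lambda}},$$
where $\chi$ runs over the weights of $V$ with multiplicity. Set
$\Delta=\rho_M-2\rho_\fg$.

\begin{defn}\label{defn. positive}
The pair $(G,M)$ is {\em positive} if $\Delta(\lambda)>0$ for every
nonzero $\lambda\in X_*(T)$.
\end{defn}

These are the good or ugly theories of Gaiotto and Witten \cite{gw};
see also \cite[\S2]{na}.

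The method applies to a wider class of reductions. Let
$\iota:G\to L$ be a homomorphism to a connected reductive group with
Lie algebra $\fl$. Fix a maximal torus of $L$ containing $\iota(T)$,
with Weyl group $W_L$. Let $J$ be a maximal two-sided ideal of
$U(\fl)$, with infinitesimal character $\nu$. Put
$$\CB=\CW\otimes U(\fl)/J,\qquad
\Phi=\Phi_M\otimes1+1\otimes\iota,\qquad
\CA=\bigl(\CB/\CB\Phi(\fg)\bigr)^G.$$

\begin{defn}\label{defn. nonresonant}
The datum $(G,M,L,J)$ is {\em non-resonant} if
$$\Delta(\lambda)+\rho_\fl(\lambda)+\pair{w\nu,\lambda}
\notin\BZ_{\leq0}$$
for every primitive $\lambda\in X_*(T)$ and every $w\in W_L$.
\end{defn}

We prove two theorems.

\begin{thm}\label{thm. higgs}
Let $(G,M)$ be a positive pair.
\begin{enumerate}
\item $X$ is a normal Cohen-Macaulay variety of dimension
$\dim M-2\dim G$, and $\gr\CA_c=R$ for all $c$.
\item If $\Delta(\lambda)-\pair{c,\lambda}\notin\BZ_{\leq0}$ for every
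primitive $\lambda\in X_*(T)$, then $\CA_c$ is simple. In particular
$\CA_0$ is simple, and so is $\CA_c$ whenever
$\abs{\mathrm{Re}\pair{c,\lambda}}<\Delta(\lambda)$ for all
$\lambda\neq0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm. general}
Let $(G,M,L,J)$ be non-resonant. Then $\CA$ is a finite, possibly
empty, product of simple algebras.
\end{thm}

\begin{remark}\label{rem. period}
Let $\varpi$ be the Weil representation of the complex group $\Sp(M)$.
For $\lambda\in X_*(T)\otimes\BR$, its spherical matrix coefficient at
$\exp\lambda$ is comparable to $e^{-2\rho_M(\lambda)}$, while the Haar
measure of $G$ in the Cartan decomposition grows like
$e^{4\rho_\fg(\lambda)}$. So positivity is the condition for the
absolute convergence of the period integral
\begin{equation}\label{equ. period}
\int_G\pair{\varpi(g)v,v'}\ \d g,
\end{equation}
an inequality of the kind studied by Benoist and Kobayashi \cite{bk}.
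We use an algebraic form of (\ref{equ. period}). The integrand becomes
a section of a simple holonomic $\cD$-module, and convergence becomes
the statement that this section lies in the minimal extension to a
compactification of $G$. Mochizuki's decomposition theorem \cite{mo}
then applies. The relation between integrability and minimal
extensions is familiar in Hodge theory (cf.\ \cite{kk}).
\end{remark}

\begin{remark}\label{rem. earlier}
When $G$ is a torus, the ideals of $\CA_c$ were determined by Musson
and Van den Bergh \cite{mv}. For nonabelian groups, simplicity
theorems were proved by Levasseur and Stafford \cite{ls} for the
classical rings of invariants, and by Van den Bergh \cite{v2} for
certain representations of $\SL_2$. Polar representations are studied
in \cite{blns}. For general $G$, Tikaradze \cite{ti} proved that
$\CA_c$ is simple for very generic $c$, provided that $M=T^*N$, that
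$\mu$ is flat and that $G$ acts freely on $\mu^{-1}(c)$ for generic
$c$. That result says nothing about a given parameter such as $c=0$.
In Theorem \ref{thm. higgs} the parameters are explicit, stabilizers
are allowed, and $M$ need not have a $G$-stable Lagrangian subspace.
\end{remark}

\begin{remark}\label{rem. sharp}
Neither hypothesis of Theorem \ref{thm. higgs} can be omitted. If
$G=\BC^\times$ and $M=T^*\BC^n$ with $n\geq2$, then $\CA_c$ is a ring
of twisted differential operators on $\mathbb{P}^{n-1}$. It has a
nonzero finite-dimensional module when
$c\in\pm(\frac n2+\BZ_{\geq0})$, and these are exactly the excluded
values. The pair $(\SO_4,T^*\BC^4)$ is not positive. Its $\CA_0$ is the
quotient of $U(\mathfrak{sl}_2)$ by the trivial central character,
which is not simple.
\end{remark}

\begin{remark}\label{rem. enveloping}
Theorem \ref{thm. general} has content already for $M=0$. For example,
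let $G$ be semisimple and let $J_1,\dots,J_k$ be maximal ideals of
$U(\fg)$ whose infinitesimal characters have real part zero. If
$k\geq3$, the reduction of $\bigotimes_iU(\fg)/J_i$ by the diagonal
action of $G$ is a finite product of simple algebras, because
$\Delta+\rho_\fl=(k-2)\rho_\fg$.
\end{remark}

Theorem \ref{thm. higgs} yields the following case of the conjecture
of Losev, Mason-Brown and Matvieievskyi.

\begin{cor}\label{cor. canonical}
Let $(G,M)$ be a positive pair, and suppose that the singular locus of
$X$ has codimension at least $4$. Then $X$ is a conical symplectic
singularity and its canonical quantization is simple.
\end{cor}

\begin{remark}\label{rem. scope}
The conjecture is known for covers of nilpotent orbits \cite{lmm,mm}
and for quiver varieties of finite or affine type \cite[\S5.5]{lmm}.
Losev \cite{lo2} formulated a related conjecture for terminalizations
and proved it for quotients by finite groups. Corollary
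\ref{cor. canonical} applies to every sufficiently large multiple of
any faithful symplectic representation (see \S\ref{sec. examples}). We
do not prove the conjecture in general. In particular, if $X$ has
leaves of codimension $2$, the simple algebra $\CA_0$ need not be the
canonical quantization.
\end{remark}

The results that we quote are stated in \S2. In \S3 we study the Higgs
branch of a positive pair, prove the first part of Theorem
\ref{thm. higgs} and give examples. In \S4 we prove Theorem
\ref{thm. general}, independently of \S3, and then deduce the second
part of Theorem \ref{thm. higgs} and Corollary \ref{cor. canonical}.

\section{Notations and preliminaries}

\paragraph{Weights}
A cocharacter $\lambda$ is identified with its derivative in the Lie
algebra of $T$. Once $\lambda$ is fixed, $V_{\geq j}$ denotes the sum
of the weight spaces of $V$ with $\pair{\chi,\lambda}\geq j$, and
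similarly for other inequalities. Fix a system of positive roots with
half sum $\rho$, and let $W_G$ be the Weyl group. If $\gamma$ is a sum
of distinct roots, then
\begin{equation}\label{equ. roots}
\abs{\pair{\gamma,\lambda}}\leq2\rho_\fg(\lambda).
\end{equation}
The function $\Delta$ is linear on the cones of a rational fan. Hence,
for a positive pair, $\Delta(\lambda)>0$ for all nonzero real
$\lambda$ as well.

\paragraph{Weyl algebras}
Write $\dim M=2d$. The algebra $\CW$ is generated by $M$, the
commutator of two vectors being their symplectic product. It is
filtered by placing $M$ in degree $1$, and $\gr\CW$ is identified with
$S=\BC[M]$. We have $[\Phi_M(\xi),v]=\xi v$ for $\xi\in\fg$, $v\in M$.
Let $x_1,y_1,\dots,x_d,y_d$ be a Darboux basis with $[y_k,x_k]=1$,
where $x_k$ has weight $\chi_k$ and $y_k$ has weight $-\chi_k$. Then
\begin{equation}\label{equ. moment}
\Phi_M(\lambda)=\sum_k\pair{\chi_k,\lambda}\Bigl(x_ky_k+\frac12\Bigr).
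\end{equation}
We fix an isomorphism $\CW\otimes\CW^\op\simeq\cD(\BA^{2d})$.

\paragraph{Modules of covariants}
Let $\beta_1,\dots,\beta_{2d}$ be the weights of $M$, and put
$$\Sigma=\Bigl\{\sum_ia_i\beta_i;\ -1<a_i<0\Bigr\}.$$
If $\pair{\psi,\lambda}<2\rho_M(\lambda)$ for all real $\lambda\neq0$,
then $\psi\in\Sigma$, since $2\rho_M$ is the support function of the
closure of $\Sigma$. A point of $M$ is {\em stable} if its orbit is
closed and its stabilizer is finite. We need the following theorem of
Van den Bergh (\cite{v1}; see also \cite[\S4.4]{sv}). Since $M$ is
self-dual, it does not matter whether $V$ or $V^*$ is used in it.

\begin{thm}\label{thm. vdb}
Suppose that $M$ has a stable point. If $V$ is irreducible with highest
weight $\gamma$ and $\gamma+2\rho\in\Sigma$, then $(V\otimes S)^G$ is
zero or a maximal Cohen-Macaulay $S^G$-module.
\end{thm}

We also use Stanley's reciprocity theorem (cf.\ \cite{st}). Let
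$C\subset\BR^n$ be a pointed rational cone with relative interior
$C^\circ$, and let $a\in\BR^n$. Then the generating functions of the
lattice points in $a+C$ and in $a-C^\circ$ agree up to sign as
rational functions.

Let $\fm$ be the graded maximal ideal of $S^G$. For a graded
Cohen-Macaulay module $N$ of dimension $e$, the top degree of
$H^e_\fm(N)$ is the degree of the Hilbert series of $N$, viewed as a
rational function (cf.\ \cite[\S4.4]{bh}).

\paragraph{Slices}
The scheme $X$ is partitioned into finitely many locally closed
strata, according to the conjugacy class of the stabilizer of the
closed orbit over a point. Let $x\in X$, let $Gm\subset\mu^{-1}(0)$ be
the closed orbit over $x$, and let $H=G_m$, with Lie algebra $\fh$.
Write
$$M_m=(\fg m)^\perp/\fg m=M_m^H\oplus M',$$
a sum of symplectic $H$-modules. By the symplectic slice theorem
(\cite{lo1}, \cite[\S5]{kn}), the completion of $X$ at $x$ is
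isomorphic, as a formal Poisson scheme, to the completion at the origin
of
\begin{equation}\label{equ. slice}
M_m^H\times\bigl(X(H^\circ,M')/\pi_0(H)\bigr).
\end{equation}
The stratum of $x$ corresponds to $M_m^H\times\{0\}$, so every stratum
has even dimension. As $H$-modules,
\begin{equation}\label{equ. slice module}
M\simeq M_m^H\oplus M'\oplus\fg/\fh\oplus(\fg/\fh)^*.
\end{equation}

\paragraph{Compactifications}
We refer to \cite[\S6.2]{bku} for toroidal compactifications of $G$.
They correspond to subdivisions of the antidominant chamber, and each
of them is dominated by a smooth projective one. Fix a smooth
projective toroidal compactification $j:G\hookrightarrow\bar G$ such
that every $T$-weight of $M\oplus\fl$ is either nonnegative or
nonpositive on each cone of the subdivision.

Each maximal cone is spanned by a basis $\lambda_1,\dots,\lambda_r$ of
$X_*(T)$. Let $U$ and $U^-$ be the standard maximal unipotent
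subgroups and put $P=U^-\times U$. For $g_1,g_2\in G$, the map
\begin{equation}\label{equ. chart}
(u^-,u,z)\longmapsto g_1u^-\,t(z)\,ug_2,\qquad
t(z)=\prod_i\lambda_i(z_i),
\end{equation}
extends to an open embedding $P\times\BA^r\hookrightarrow\bar G$, in
which $G$ is the locus $z_1\cdots z_r\neq0$. These charts cover
$\bar G$. Let $\d g$ be a bi-invariant algebraic volume form on $G$. By
the usual formula on the big cell, in the chart (\ref{equ. chart}) it
is a constant multiple of
\begin{equation}\label{equ. volume}
\prod_iz_i^{-2\rho_\fg(\lambda_i)-1}\ \d u^-\,\d u\,\d z.
\end{equation}

\paragraph{$\cD$-modules}
All $\cD$-modules are algebraic and quasi-coherent. We write $f_+$ for
the direct image, and $\omega_Z$ for the canonical bundle of a smooth
variety $Z$. The next theorem, conjectured by Kashiwara, is due to
Mochizuki \cite[\S19.4]{mo}. It does not assume regular singularities.

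\begin{thm}\label{thm. mochizuki}
Let $f$ be a projective morphism of smooth complex quasi-projective
varieties and $\CM$ a semisimple holonomic $\cD$-module on its source.
Then every cohomology module $H^if_+\CM$ is semisimple.
\end{thm}

Let $\Fl$ be the flag variety of $L$, and put
$Y=\BA^{2d}\times\Fl\times\Fl$. Let $U_\nu$ be the quotient of $U(\fl)$
by the central character $\nu$. Choose a sheaf $\cD_Y$ of twisted
differential operators, with dominant twists on the two flag varieties,
such that
$$\Gamma(Y,\cD_Y)=\CW\otimes\CW^\op\otimes U_\nu\otimes U_\nu^\op.$$
This algebra maps onto $\CB\otimes\CB^\op$. By Beilinson and Bernstein
\cite{bb}, the functor $\Gamma$ is exact on $\cD_Y$-modules and takes a
simple module to a simple module or to zero. The same holds on
$G\times Y$, as $G$ is affine. The simple Harish-Chandra bimodule
$U(\fl)/J$ is the space of global sections of a holonomic twisted
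$\cD$-module on $\Fl\times\Fl$.

Theorem \ref{thm. mochizuki} remains true for these twisted modules and
the projection $\bar G\times Y\to Y$. Indeed, they become untwisted
after pull-back along a torus bundle $\tilde Y\to Y$. Locally this
pull-back is the external product with a rank one connection on a
torus. Hence it preserves holonomicity and the lattice of submodules,
and it commutes with the direct image along $\bar G$.

For Theorem \ref{thm. higgs} only the case where $L$ is a torus is
needed. Then $Y=\BA^{2d}$ and there is no twist.

\paragraph{Quantizations}
Let $Z$ be a conical symplectic singularity whose bracket has degree
$-2$. By \cite[\S3]{lo3}, its filtered quantizations are classified by
$\mathfrak P/W_Z$, where $\mathfrak P$ is a vector space and $W_Z$ is
the Namikawa Weyl group. This group is trivial if $Z$ has no leaves of
codimension $2$. The {\em canonical quantization} is the one with
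parameter $0$. The opposite algebra of a quantization is again a
quantization, once the identification of its associated graded algebra
with $\BC[Z]$ is multiplied by $(\sqrt{-1})^k$ in degree $k$. This
operation changes the sign of the parameter (cf.\ \cite[\S3]{bpw},
\cite[\S5]{lmm}).

\section{Higgs branches of positive pairs}

In this section $(G,M)$ is a positive pair. For large representations
of cotangent type, results on the singularities of $X$ were obtained by
Herbig, Schwarz and Seaton \cite{hss}. The comparison of positivity
with the geometry of $\mu^{-1}(0)$ was proposed in \cite[\S2]{na}.

\subsection{The invariant Koszul complex}

\begin{lem}\label{lem. stable}
The representation $M$ has a stable point. In particular $S^G$ has
dimension $e=\dim M-\dim G$.
\end{lem}

\begin{proof}
Suppose not. By the Hilbert-Mumford criterion there is a nonzero
$\lambda\in X_*(T)$ such that $G\cdot M_{\geq0}$ is dense in $M$. So
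$\fg m+M_{\geq0}=M$ for some $m\in M_{\geq0}$. For each $k\geq1$, the
map $\fg\to M/M_{>-k}$, $\xi\mapsto\xi m$, is then surjective and
vanishes on $\fg_{>-k}$. Hence $\dim M_{\leq-k}\leq\dim\fg_{\leq-k}$.
Summing over $k$ gives $\rho_M(\lambda)\leq\rho_\fg(\lambda)$, which
contradicts positivity.
\end{proof}

Let $C_\bullet$ be the $G$-invariant part of the Koszul complex of
$\mu$:
$$C_i=(\textstyle\bigwedge^i\fg\otimes S)^G,\qquad0\leq i\leq\dim G.$$
We place $\fg$ in degree $2$, so that the differential is homogeneous.
Then $H_0(C_\bullet)=R$, and each $H_i(C_\bullet)$ is a finitely
generated $R$-module.

\begin{lem}\label{lem. covariants}
Each nonzero $C_i$ is a maximal Cohen-Macaulay $S^G$-module, and
$H^e_\fm(C_i)$ lies in degrees at most $2i-\dim M$.
\end{lem}

\begin{proof}
Let $\gamma$ and $\gamma'$ each be a sum of distinct roots. By
(\ref{equ. roots}),
$$\pair{\gamma'\pm\gamma,\lambda}\leq4\rho_\fg(\lambda)
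<2\rho_M(\lambda)\qquad(\lambda\neq0),$$
so $\gamma'\pm\gamma\in\Sigma$. Take $\gamma'=2\rho$ and let $\gamma$
be a highest weight of $\bigwedge^i\fg$. The first assertion then
follows from Lemma \ref{lem. stable} and Theorem \ref{thm. vdb}.

Let $h_\psi(q)$ be the Hilbert series of the $\psi$-weight space of
$S$. By the Weyl character formula, the Hilbert series of $C_i$ is
$q^{2i}$ times a linear combination of the $h_\psi$ with
$\psi=(\rho-w\rho)-\gamma$, where $w\in W_G$ and $\gamma$ is a weight
of $\bigwedge^i\fg$. Such a $\psi$ lies in $\Sigma$. Write
$\psi=\sum a_k\beta_k$ with $-1<a_k<0$, and put
$$C=\Bigl\{y\in\BR^{2d}_{\geq0};\ \sum_ky_k\beta_k=0\Bigr\}.$$
The monomials of weight $\psi$ correspond to the lattice points of
$a+C$. Every lattice point of $a-C^\circ$ has all its coordinates at
most $-1$. By reciprocity, $h_\psi$ has degree at most $-2d$. This
gives the second assertion.
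\end{proof}

\begin{lem}\label{lem. point}
If $\dim X=0$, then $\dim M=2\dim G$ and $R=\BC$.
\end{lem}

\begin{proof}
The homology of $C_\bullet$ has finite length, and its terms have local
cohomology only in degree $e$. The two spectral sequences for the local
hypercohomology of $C_\bullet$ therefore give a graded isomorphism
$$R=H_0(C_\bullet)\simeq H_e\bigl(H^e_\fm(C_\bullet)\bigr).$$
As $R\neq0$, we get $e\leq\dim G$, that is, $\dim M-2\dim G\leq0$. By
Lemma \ref{lem. covariants}, $R$ lies in degrees at most
$2e-\dim M=\dim M-2\dim G$. Since $1\in R$ has degree $0$, both claims
follow.
\end{proof}

\subsection{Normality}

The next proposition contains the first part of Theorem
\ref{thm. higgs}.

\begin{prop}\label{prop. normal}
The ring $R$ is a normal Cohen-Macaulay domain of dimension
$\dim M-2\dim G$. The Poisson bracket is nondegenerate on the smooth
locus of $X$, and $\gr\CA_c=R$ for every $c$.
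\end{prop}

\begin{proof}
Let $x\in X$, and keep the notation of (\ref{equ. slice}). By
(\ref{equ. slice module}), the function $\rho_{M'}-2\rho_\fh$ agrees
with $\rho_M-2\rho_\fg$ on the cocharacters of $H$. So $(H^\circ,M')$
is positive.

Suppose that the stratum of $x$ has dimension $\dim_xX$. Then the cone
$X(H^\circ,M')$ has dimension $0$. By Lemma \ref{lem. point}, it is a
reduced point and $\dim M'=2\dim H$. Hence $X$ is smooth and symplectic
at $x$, and by (\ref{equ. slice module}) its dimension there is
$$\dim M_m^H=\dim M-2\dim G.$$
This applies to a general point of each irreducible component, so $X$
is equidimensional of that dimension. It then applies to every stratum
of dimension $\dim X$. The other strata have codimension at least $2$,
because their dimensions are even.

Next we show that $H_i(C_\bullet)=0$ for $i>0$. Otherwise, let
$\fp\subset S^G$ be a prime which is minimal in the support of
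$\bigoplus_{i>0}H_i(C_\bullet)$. It belongs to $X$, so its height is at
least $e-\dim X=\dim G$. The complex $(C_\bullet)_\fp$ has length at
most $\dim G$, its terms have depth at least $\dim G$, and its higher
homology has finite length. By the acyclicity lemma of Peskine and
Szpiro \cite{ps}, this higher homology vanishes, a contradiction.

Thus $R$ has a resolution of length $\dim G$ by modules of depth $e$.
Its depth is at least $e-\dim G=\dim R$, so it is Cohen-Macaulay. By
Serre's criterion it is normal, and being connected graded it is a
domain. The degeneracy locus of the bracket on the smooth locus is a
divisor contained in a set of codimension at least $2$, so it is empty.

Finally, $\CA_c$ is the zeroth homology of the invariant
Chevalley-Eilenberg complex $(\CW\otimes\bigwedge^\bullet\fg)^G$, where
$\fg$ acts on $\CW$ by right multiplication through $\Phi_M-c$. This
complex has an exhaustive filtration, bounded below, whose associated
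graded complex is $C_\bullet$. Since $H_1(C_\bullet)=0$, we obtain
$\gr\CA_c=R$.
\end{proof}

\subsection{Examples}\label{sec. examples}

\subsubsection{Multiples of a representation}
Let $M_0$ be a faithful symplectic representation and
$M=M_0^{\oplus k}$. The pair $(G,M)$ is positive for large $k$. A
stratum with stabilizer $H\neq1$ has dimension at most
$\dim M^H\leq\dim M-2k$, while $X$ is smooth along the stratum with
$H=1$. So Corollary \ref{cor. canonical} applies once moreover
$k\geq\dim G+2$. If $M_0$ is irreducible and $k$ is odd, then $M$ has
no $G$-stable Lagrangian subspace.

\subsubsection{Binary forms}
Let $G=\SL_2$ and let $M$ be the space of binary forms of odd degree
$n$. On the positive coroot, $\Delta$ takes the value $(n+1)^2/8-2$.
Hence $\CA_0$ is simple for $n\geq5$, and $\dim X=n-5$.

The stabilizer $H$ of a nonzero closed orbit does not contain $-1$, so
it is cyclic of odd order. If $H\neq1$, then $\dim M^H\leq n/3+1$, and
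the corresponding stratum has dimension $\dim M^H-2$. Its codimension
is therefore at least $2n/3-4$. Thus Corollary \ref{cor. canonical}
applies for all odd $n\geq11$. Here $R$ has no nonzero elements of
degree $2$, so $X$ carries no nontrivial Hamiltonian torus action
commuting with the dilations.

\section{Proof of Theorem \ref{thm. general}}

Fix a non-resonant datum $(G,M,L,J)$. The algebra $\CB$ is simple with
center $\BC$. The group $G$ acts rationally on it, and the derivative
of this action is $\xi\mapsto[\Phi(\xi),\cdot\,]$.

We begin with a computation of lowest weights. Shifts of the same kind
occur in the work of McGerty and Nevins \cite{mn} on unstable strata.

\begin{lem}\label{lem. lowest weight}
Let $\lambda\in X_*(T)$, and let $\CI_\lambda$ be the left ideal of
$\CB$ generated by $M_{<0}$ and $\fl_{<0}$. Then
$b_\lambda(\Phi(\lambda))\in\CI_\lambda$, where
$$b_\lambda(s)=\prod_{w\in W_L}\bigl(s-\rho_M(\lambda)
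-\rho_\fl(\lambda)-\pair{w\nu,\lambda}\bigr).$$
\end{lem}

\begin{proof}
In (\ref{equ. moment}), choose the basis so that
$\pair{\chi_k,\lambda}\geq0$ for all $k$. This gives
$$\Phi_M(\lambda)-\rho_M(\lambda)\in\CW M_{<0}.$$

Let $\fl_0$ be the centralizer of $\lambda$ in $\fl$, and put
$\eta=\iota(\lambda)-\rho_\fl(\lambda)\in U(\fl_0)$. The coefficients
of $\prod_w(s-\pair{w\,\cdot\,,\lambda})$ are $W_L$-invariant
polynomials. Let $\zeta_k$ be the central element of $U(\fl)$ that
corresponds to the coefficient of $s^k$. Modulo $U(\fl)\fl_{<0}$, it is
congruent to its Harish-Chandra projection $\zeta'_k$, a central
element of $U(\fl_0)$.

Let $\rho'$ be the half sum of the roots in $\fl_{>0}$. At an
infinitesimal character $\nu'$ of $\fl_0$, the element $\zeta'_k$ takes
the value $\zeta_k(\nu'-\rho')$, and $\eta$ takes the value
$\pair{\nu'-\rho',\lambda}$. The factor with $w=1$ shows that
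$\sum_k\eta^k\zeta'_k=0$. Since $\zeta_k-\zeta_k(\nu)\in J$, we get
$$\prod_{w\in W_L}\bigl(\eta-\pair{w\nu,\lambda}\bigr)
\in J+U(\fl)\fl_{<0}.$$
The two displayed relations give the lemma, because $\Phi_M(\lambda)$
and $\eta$ commute in $\CB$.
\end{proof}

We now define the algebraic substitute for the integrand of
(\ref{equ. period}). Let $\CK=\BC[G]\otimes\CB$ be the space of regular
maps $F:G\to\CB$. One may think of $F$ as the operator-valued function
$F(g)\varpi(g)$. For $a,b\in\CB$ and $\xi\in\fg$, put
$$(a\cdot F\cdot b)(g)=aF(g)g(b),\qquad
(\nabla_\xi F)(g)=\frac{\d}{\d s}\Big|_{s=0}F(e^{s\xi}g)
+F(g)\Phi(\xi).$$
The operators $\nabla_\xi$ lift the right-invariant vector fields,
satisfy $[\nabla_\xi,\nabla_{\xi'}]=-\nabla_{[\xi,\xi']}$, and commute
with both actions of $\CB$. So $\CK$ is a module over
$\cD(G)\otimes\CB\otimes\CB^\op$. Its integral over $G$ is the
$\CB$-bimodule
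$$\CH=\CK/\nabla_\fg\CK.$$
Let $u\in\CH$ be the class of the constant function $1$.

The group $G\times G$ acts rationally on $\CK$ by
$$\bigl((h_1,h_2)F\bigr)(g)=h_1\bigl(F(h_1^{-1}gh_2)\bigr).$$
If $F'=(h_1,h_2)F$, this action takes $a\cdot F\cdot b$ to
$h_1(a)\cdot F'\cdot h_2(b)$, and $\nabla_\xi F$ to
$\nabla_{\Ad(h_1)\xi}F'$. In particular it descends to $\CH$.

\begin{lem}\label{lem. invariants}
There is an isomorphism of $\CB^G$-bimodules
$\CH^{G\times G}\simeq\CA$ taking $u$ to $1$. Every
$\CB$-subbimodule of $\CH$ is stable under $G\times G$.
\end{lem}

\begin{proof}
Take invariants in the exact sequence
$\fg\otimes\CK\to\CK\to\CH\to0$. Invariance under the second factor
forces a function to be constant. We obtain the exact sequence
$$(\fg\otimes\CB)^G\longrightarrow\CB^G\longrightarrow
\CH^{G\times G}\longrightarrow0,$$
whose first map is induced by $\xi\otimes b\mapsto b\Phi(\xi)$. This
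proves the first assertion.

For $\xi\in\fg$, differentiating the action gives
$$(\xi,0)F=\Phi(\xi)\cdot F-\nabla_\xi F.$$
Let $(\xi_k)$ be a basis of $\fg$, and write
$\Ad(g)\xi=\sum_kf_k(g)\xi_k$. Since $G$ is unimodular,
$$(0,\xi)F=-F\cdot\Phi(\xi)+\sum_k\nabla_{\xi_k}(f_kF).$$
Thus $\fg\oplus\fg$ acts on $\CH$ through $\CB\otimes\CB^\op$. The
second assertion follows because $G$ is connected.
\end{proof}

We also write $\CK$ for the corresponding sheaf on $G$. The following
lemma plays the role of the convergence of (\ref{equ. period}). It is
the only place where non-resonance is used.

\begin{lem}\label{lem. boundary}
Let $\CK'\subset j_*\CK$ be a quasi-coherent
$\cD_{\bar G}\otimes\CB\otimes\CB^\op$-submodule with $\CK'|_G=\CK$.
Then $\d g\otimes1$ is a global section of
$\omega_{\bar G}\otimes\CK'$.
\end{lem}

\begin{proof}
We work in a chart (\ref{equ. chart}), and write
$g=\gamma\,t(z)\,\gamma'$ with regular maps $\gamma,\gamma':P\to G$.
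The sections of $j_*\CK$ over this chart form the space
$\BC[P][z_1^{\pm1},\dots,z_r^{\pm1}]\otimes\CB$. Let $K'$ be the
subspace of sections of $\CK'$. Since $\CK'|_G=\CK$, the monomial $z^m$
lies in $K'$ when all entries of $m\in\BZ^r$ are large. By
(\ref{equ. volume}) and descending induction, it is enough to prove
that
\begin{equation}\label{equ. descent}
z_iz^m\in K'\ \textrm{ and }\ m_i\geq-2\rho_\fg(\lambda_i)-1
\quad\Longrightarrow\quad z^m\in K'.
\end{equation}

Assume the left-hand side of (\ref{equ. descent}), and consider the
left ideal
$$\fa=\{F\in\BC[P]\otimes\CB;\ z^mF\in K'\}$$
of $\BC[P]\otimes\CB$. The maps $\gamma$ and $\gamma'$ define
automorphisms of this algebra. Put $h=\gamma(\Phi(\lambda_i))$. At the
point $g$, the vector field $z_i\partial_{z_i}$ agrees with the
right-invariant vector field attached to $\Ad(\gamma)\lambda_i$. Hence,
in the $\cD$-module $j_*\CK$,
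$$\partial_{z_i}(z_iz^m)=z^m(m_i+1+h).$$
So $h+m_i+1\in\fa$.

Next let $v\in M\oplus\fl$ be a vector of weight $\chi$ with
$\pair{\chi,\lambda_i}<0$. By the choice of $\bar G$, we have
$\pair{\chi,\lambda_k}\leq0$ for all $k$. Therefore
$\chi(t(z))^{-1}\in z_i\BC[z]$ and $\chi(t(z))^{-1}z^m\in K'$. Extend
the right action of $\CB$ linearly over $\BC[P]$. Since
$g(\gamma'^{-1}v)=\chi(t(z))\gamma(v)$, we find
$$z^m\gamma(v)=\bigl(\chi(t(z))^{-1}z^m\bigr)\cdot\gamma'^{-1}(v)
\in K'.$$
It follows that $\gamma(\CI_{\lambda_i})\subset\fa$. By Lemma
\ref{lem. lowest weight}, $b_{\lambda_i}(h)\in\fa$.

Thus $\fa$ contains the constant $b_{\lambda_i}(-m_i-1)$. Up to sign,
this is the product over $w\in W_L$ of the numbers
$$\bigl(m_i+1+2\rho_\fg(\lambda_i)\bigr)
+\Delta(\lambda_i)+\rho_\fl(\lambda_i)+\pair{w\nu,\lambda_i}.$$
The term in parentheses is a nonnegative integer, and $\lambda_i$ is
primitive. By non-resonance none of these numbers vanishes. So
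$1\in\fa$, which proves (\ref{equ. descent}).
\end{proof}

\begin{lem}\label{lem. holonomic}
There is a simple holonomic $\cD_G\boxtimes\cD_Y$-module $\CM$ with
$\Gamma(G\times Y,\CM)\simeq\CK$.
\end{lem}

\begin{proof}
We first check that $\CK$ is simple. The two actions of $\CB$, together
with $\BC[G]$, generate all left and right multiplications of the
algebra $\BC[G]\otimes\CB$. As $\CB$ is simple with center $\BC$, a
submodule of $\CK$ has the form $I\otimes\CB$ for an ideal $I$ of
$\BC[G]$. The formula for $\nabla$ shows that $I$ is stable under all
vector fields. Hence $I=0$ or $I=\BC[G]$.

We have $\CK=\CK_1\otimes_{\BC[G]}\CK_2$, where $\CK_1$ and $\CK_2$ are
formed in the same way from $\CW$ and $U(\fl)/J$. Let $E\subset\BC[G]$
be a finite-dimensional generating subspace, stable under translations,
which contains $1$ and the matrix coefficients of $M$. The algebra
$\cD(G)\otimes\CW\otimes\CW^\op$ is generated by $E$, $\fg$ and two
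copies of $M$. These generators map $E^k\otimes\CW_{\leq2k}$ into
$E^{k+1}\otimes\CW_{\leq2k+2}$, and
$$\dim\bigl(E^k\otimes\CW_{\leq2k}\bigr)=O\bigl(k^{\dim G+2d}\bigr).$$
So the cyclic module $\CK_1$ has Gelfand-Kirillov dimension at most
$\dim(G\times\BA^{2d})$, and is holonomic on $G\times\BA^{2d}$.

Let $\CN$ be a holonomic twisted $\cD$-module on $\Fl\times\Fl$ with
global sections $U(\fl)/J$. Pull $\CO_G\boxtimes\CN$ back by the
automorphism $(g,x,y)\mapsto(g,x,\iota(g)y)$ of
$G\times\Fl\times\Fl$. The result $\CN'$ is holonomic, and its space of
sections is $\BC[G]\otimes U(\fl)/J$. On this space the right action of
$U(\fl)$ is twisted by $g$, and the right-invariant vector field
attached to $\xi$ acquires the additional term $F\mapsto F\iota(\xi)$.
So $\Gamma(\CN')=\CK_2$.

The module $\CK_1\otimes_{\CO_G}\CN'$ on $G\times Y$ is the pull-back
of an external product along the diagonal of $G$. Hence it is
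holonomic, and its module of global sections is $\CK$. Since $\Gamma$
is exact and $\CK$ is simple, exactly one of its composition factors
has nonzero sections. We take this factor for $\CM$.
\end{proof}

\begin{lem}\label{lem. main lemma}
The $\CB$-bimodule $\CH_0=\CB\cdot u\cdot\CB$ is semisimple.
\end{lem}

\begin{proof}
Let $p:G\times Y\to Y$ and $\bar p:\bar G\times Y\to Y$ be the
projections. We write $j$ also for the affine open embedding
$G\times Y\hookrightarrow\bar G\times Y$. With $\CM$ as in Lemma
\ref{lem. holonomic}, let $\CM'=j_{!*}\CM\subset j_*\CM$ be the minimal
extension. It is simple and holonomic. By Theorem \ref{thm. mochizuki},
$H^0\bar p_+\CM'$ is semisimple, and hence so is its module of global
sections.

The direct image $p_+\CM$ is computed by the relative de Rham complex,
whose last term $\omega_G\otimes\CM$ sits in degree $0$. Since $G$ is
affine and $\d g$ is bi-invariant, $H^0p_+\CM$ is the cokernel of
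$\nabla:\fg\otimes p_*\CM\to p_*\CM$. By the exactness of $\Gamma$, its
module of global sections is $\CH$. The inclusion $\CM'\subset j_*\CM$
therefore induces a homomorphism
\begin{equation}\label{equ. comparison}
\Gamma(Y,H^0\bar p_+\CM')\longrightarrow\Gamma(Y,H^0p_+\CM)=\CH,
\end{equation}
whose image is a semisimple bimodule.

Let $\CK'$ be the sheaf-theoretic direct image of $\CM'$ on $\bar G$.
It satisfies the hypotheses of Lemma \ref{lem. boundary}. So
$\d g\otimes1$ is a global section of $\omega_{\bar G}\otimes\CM'$, the
last term of the relative de Rham complex of $\CM'$. It defines an
element of the source of (\ref{equ. comparison}), and the image of this
element is $u$. Hence $\CH_0$ is contained in a semisimple bimodule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm. general}]
By Lemma \ref{lem. invariants}, we may identify $\CA$ with
$\CH^{G\times G}=\CB^G\cdot u$, which is contained in $\CH_0$. Let $I$
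be a two-sided ideal of $\CA$. The surjection
$\CB\otimes I\otimes\CB\to\CB\cdot I\cdot\CB$ is
$G\times G$-equivariant, so
$$(\CB\cdot I\cdot\CB)^{G\times G}=\CB^G\cdot I\cdot\CB^G=I.$$
By Lemma \ref{lem. main lemma}, there is a subbimodule $\CH'$ with
$\CH_0=\CB\cdot I\cdot\CB\oplus\CH'$. It is stable under $G\times G$ by
Lemma \ref{lem. invariants}. Taking invariants, we get
$$\CA=I\oplus(\CH')^{G\times G},$$
and the second summand is again a two-sided ideal. Thus $\CA$ is
semisimple as a bimodule over itself. As it is generated by $1$, it is
a finite direct sum of minimal two-sided ideals, each of which is a
simple unital algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm. higgs}]
The first part is contained in Proposition \ref{prop. normal}. For the
second, take $L=G/[G,G]$, and let $J$ be the kernel of the character
$-c$ of $U(\fl)$. Then $\CA=\CA_c$, $\rho_\fl=0$ and $\nu=-c$, so the
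datum is non-resonant. By Theorem \ref{thm. general}, $\CA_c$ is a
finite product of simple algebras. By Proposition \ref{prop. normal},
$\gr\CA_c$ is a domain, and hence so is $\CA_c$. Therefore there is
exactly one factor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor. canonical}]
By Proposition \ref{prop. normal}, $X$ is a normal conical variety
whose smooth locus is symplectic. Since the singular locus has
codimension at least $4$, the symplectic form extends to any
resolution, by Flenner's theorem \cite{fl}. So $X$ is a conical
symplectic singularity, its Namikawa Weyl group is trivial, and $\CA_0$
is one of its filtered quantizations.

Multiplication by $\sqrt{-1}$ on $M$ extends to a $G$-equivariant
anti-automorphism of $\CW$ which sends $\Phi_M$ to $-\Phi_M$. We have
$(\CW\Phi_M(\fg))^G=(\Phi_M(\fg)\CW)^G$, because the projection to
invariants kills all commutators with $\Phi_M(\fg)$. So this map
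descends to an anti-automorphism of $\CA_0$, acting by $(\sqrt{-1})^k$
on the degree $k$ part of $R$. The parameter of $\CA_0$ is therefore
equal to its negative, hence zero. Thus $\CA_0$ is the canonical
quantization, and it is simple by Theorem \ref{thm. higgs}.
\end{proof}

\end{document}
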